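# Fast Locality-Sensitive Hashing with the Optimal Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

Locality-sensitive hashing (LSH) is a basic tool for near neighbor search in high dimensions. For Euclidean distance and approximation factor $c$, the best possible exponent of an LSH family is $1/c^2$. The known families that come within $\epsilon$ of this exponent need time exponential in a power of $1/\epsilon$ to hash one point, and it has been open whether optimal partitions can be stored and searched efficiently. We show that they can. For every fixed $\nu>0$, we give a family on $\mathbb R^d$ whose exponent is at most $1/c^2+\epsilon$ for all $c$ at once, and whose functions are stored and evaluated in $O(d\epsilon^{-4-\nu})$ space and time. The main step is a volume criterion: a lattice tiling has a nearly optimal exponent as soon as its cell overlaps a ball of comparable volume in a subexponentially small fraction. We also obtain polynomial evaluation time on the sphere and in $\ell_p$ for $0<p\le 2$. A second tiling reduces the $n^{o(1)}$ overhead in the query time $n^{1/c^2+o(1)}$ of Andoni and Indyk to a polylogarithmic factor.

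## 1 Introduction

Locality-sensitive hashing [IM98] solves approximate near neighbor search by means of random partitions of space. Suppose points at distance at most $r$ share a part with probability at least $p_1$, and points at distance at least $cr$ do so with probability at most $p_2$. Then a query on $n$ points costs about $n^\rho$ hash evaluations, where $\rho=\ln(1/p_1)/\ln(1/p_2)$. One therefore wants both a small exponent $\rho$ and a fast hash function.

In Euclidean space these two goals have been met only separately. Random projections onto a line take $O(d)$ time, but their exponent is about $1/c$ [DIIM04]. Andoni and Indyk [AI06a] project to $\mathbb R^k$ and carve that space into balls, which gives $\rho=1/c^2+O(\log k/\sqrt k)$. The limit $1/c^2$ is optimal [OWZ14], but locating a point takes $k^{O(k)}$ time. Reaching $1/c^2+\epsilon$ thus costs $\exp(\tilde O(\epsilon^{-2}))$.

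Andoni and Indyk proposed to replace the balls by a lattice with a fast decoder. Chandrasekaran, Dadush, Gandikota and Grigorescu [CDGG18] proved that for each $c$ some lattice has $\rho=1/c^2+O(1/\sqrt k)$. Their lattice is unstructured, and they decode it in time $2^{k+o(k)}$. They left open whether optimal partitions can have low space and query complexity, whether their result can be made constructive, and whether one lattice works for every $c$.

The situation on the sphere is similar. Andoni, Indyk, Laarhoven, Razenshteyn and Schmidt [AIL+15] showed that the trade-off of cross-polytope LSH between the exponent and the number of parts is nearly optimal. A substantially faster family must therefore be evaluated in time sublinear in its number of parts.

This leaves the following question:

> *Can a hash family come within $\epsilon$ of the optimal exponent and be evaluated in time polynomial in $d$ and $1/\epsilon$?*

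We answer it affirmatively. Our results are the following.

- We prove that one number, which we call the *defect* $K$ of a tiling of $\mathbb R^k$, controls its quality: $\rho\le 1/c^2+O(\sqrt{K/k})$ for all $c\ge1$ (Theorem 4.6).
- We give a Euclidean family with $\rho\le 1/c^2+\epsilon$ and with space and evaluation time $O(d\epsilon^{-4-\nu})$ (Theorem 5.6).
- We construct, in randomized polynomial time, a single lattice whose Voronoi partition is asymptotically optimal for every $c$ (Corollary 5.7).
- We obtain $d\cdot\mathrm{poly}(1/\epsilon)$ evaluation time on the sphere and in $\ell_p$. We also give a data-independent structure with query time $d\,n^{1/c^2}\log^{O(1)}n$ (Section 6).

### 1.1 Related Work

**Hashing on the sphere.** Spherical partitions are the main component of the data-dependent structure of [AR15], which has exponent $1/(2c^2-1)$. Cross-polytope LSH [AIL+15, KW17] locates a point in time roughly linear in the number of parts. Locality-sensitive filters [BDGL16, ALRW17, Chr17] use product or tree structure to save time. They place each point in many buckets, so they are not partitions.

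**Codes as hash functions.** Hashing a point to a nearby codeword is an old idea; see [GMO10] for Hamming space and [Laa19] for spherical codes. Polar codes have been used in this way for near neighbor search [TH23]. We know of no earlier proof that an efficiently decodable code or lattice gives the optimal Euclidean exponent.

**Polar codes and lattice decoding.** Our first tiling combines known ideas from coding theory: polarization [Ari09, Ari10], multilevel and polar lattices [FTC00, LYLW19], and randomized successive decoding [KU10]. Large kernels are known to polarize at a nearly optimal rate [FHMV21, GRY20, WD21], and we include a short proof of the version we need. Our second tiling uses enumeration with linear pruning, together with the cyclic-shift argument of [GNR10].

**Roadmap.** Section 2 fixes notation and recalls standard inequalities. Section 3 outlines the proofs. Section 4 bounds the exponent in terms of the defect. Section 5 builds two tilings of small defect. Section 6 gives the applications, whose proofs are in the appendix.

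## 2 Preliminaries

We write $\|x\|$ for the Euclidean norm and $|A|$ for the volume of $A\subseteq\mathbb R^k$, where $k\ge2$. Let $\varphi_\tau$ be the density of $N(0,\tau I_k)$, and let $\gamma$ be the standard Gaussian measure. Let $B$ be the ball of radius $\sqrt k$ around the origin, and put $V_k=(2\pi e)^{k/2}$. Entropies are in bits, and $h_2$ is the binary entropy function.

Running times count operations on real numbers, including floors, elementary functions and draws from standard distributions. The notation $\tilde O(f)$ hides powers of $\log f$.

### 2.1 Definitions

**Definition 2.1 (LSH).** A random function $h$ is *$(r,cr,p_1,p_2)$-sensitive* if $\Pr[h(x)=h(x')]$ is at least $p_1$ whenever $x,x'$ are at distance at most $r$, and at most $p_2$ whenever they are at distance at least $cr$. Its exponent is $\rho=\ln(1/p_1)/\ln(1/p_2)$.

**Definition 2.2 (Rounding map).** A *rounding map* for a full-rank lattice $\Lambda\subset\mathbb R^k$ is a measurable map $Q:\mathbb R^k\to\Lambda$ with $Q(v+\lambda)=Q(v)+\lambda$ for all $\lambda\in\Lambda$. Its *cell* is $\mathcal C=Q^{-1}(0)$.

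The cell contains one point of each coset of $\Lambda$, so $|\mathcal C|=\det\Lambda$. Conversely, any measurable rule that picks a representative $\hat u$ of the coset $v+\Lambda$ defines a rounding map $Q(v)=v-\hat u$.

### 2.2 Standard Inequalities

**Fact 2.3 (Stirling).** $V_k/(2\sqrt k)\le |B|\le V_k/\sqrt{\pi k}$.

**Lemma 2.4 (Riesz rearrangement, see [LL01]).** Among measurable sets $A$ of a given finite volume, a ball maximizes $\iint_{A\times A}\varphi_\tau(u-v)\,du\,dv$.

**Lemma 2.5 (Hypercontractivity [Nel73]).** Let $\alpha\in[0,1]$ and $z'=\alpha z+\sqrt{1-\alpha^2}\,g$, where $z,g$ are independent standard Gaussian vectors. Then $\Pr[z,z'\in E]\le\gamma(E)^{2/(1+\alpha)}$ for every measurable $E$.

**Fact 2.6.** For $p\in[0,1]$,
$$4p(1-p)\le h_2(p)\le2\sqrt{p(1-p)},\qquad (1-2p)^2\le 2\ln 2\cdot(1-h_2(p)).$$

If $M$ is uniform in $\mathrm{GL}_\ell(\mathbb F_2)$ and $x\ne0$, then $Mx$ is a uniform nonzero vector. In particular, its first $i$ coordinates vanish with probability at most $2^{-i}$. So the leftover hash lemma applies, and we use its usual smoothed form.

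**Lemma 2.7 (Leftover hashing [ILL89]).** Let $X\in\mathbb F_2^\ell$ have conditional law $p(\cdot\mid Y)$, and let $(X,Y)$ be independent of $M$. Suppose $\Pr[p(X\mid Y)>2^{-i-w}]\le\delta$. Then $((MX)_{\le i},Y,M)$ is within total variation distance $\delta+2^{-w/2}$ of the same triple with its first entry replaced by independent uniform bits.

## 3 Technical Overview

We project a point to $\mathbb R^k$, add a random shift, and round the result to a lattice. The collision probability is then the probability that a uniform point of the cell stays in the cell after a Gaussian step. Earlier analyses compute this quantity for a ball, or on average over all lattices. We need to bound it for the cell of a fast decoder, about whose shape we know very little.

Two inequalities make the shape almost irrelevant. For far pairs, the cell does no worse than a ball of the same volume, by rearrangement. For near pairs, we discard everything except the part $A$ of the cell that lies in $B$. The contribution of $A$ is a squared $L_2$ norm, and Cauchy–Schwarz against one Gaussian function bounds it in terms of $|A|$ alone. At distance $\Delta$, both bounds have leading term $\exp(-k\Delta^2/8)$. Since $k\Delta^2$ may be large while $\Delta$ is small, we can afford to lose a factor $e^{o(k)}$ in volume.

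It remains to find a lattice of determinant about $|B|$ and a fast decoder that recovers an $e^{-o(k)}$ fraction of the points of $B$ from their cosets. We write a Gaussian vector in binary and pass each bit plane through a recursive linear transform. After the transform, all but $k^{1/2+o(1)}$ of the bits are nearly uniform or nearly determined by the earlier ones. We choose the lattice so that the coset reveals the nearly uniform bits, and the decoder guesses the rest. This loses a factor $\exp(k^{1/2+o(1)})$ and takes nearly linear time.

A slower decoder loses only a polynomial factor. For a random triangular lattice, it searches among the vectors whose partial sums of squares stay below a line. This takes time $e^{O(\sqrt k)}$, which is small enough to remove the $n^{o(1)}$ overhead in near neighbor search.

## 4 Hashing from Tilings of Small Defect

Section 4.1 defines the hash family. Sections 4.2 and 4.3 treat near and far pairs, and Section 4.4 combines the two bounds.

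### 4.1 Definitions

**Definition 4.1 (Defect).** A *rounding scheme* is a random pair $(\Lambda,Q)$ of a lattice and a rounding map for it, where $D=\det\Lambda$ is not random. It has *defect* $K$ if
$$D\le e^{K}V_k\qquad\text{and}\qquad \mathbb E\,|\mathcal C\cap B|\ge e^{-K}V_k .$$

By Fact 2.3, every defect satisfies $e^{2K}\ge\pi k$.

**Definition 4.2 (Hash family).** Draw $(\Lambda,Q)$, a shift $t$ that is uniform modulo $\Lambda$, and an independent matrix $G\in\mathbb R^{k\times d}$ of independent standard Gaussians. Set $h(x)=Q(Gx+t)$.

**Lemma 4.3.** If $\|x-x'\|=\Delta>0$, then $\Pr[h(x)=h(x')]$ equals
$$p(\Delta)=\frac1D\,\mathbb E\iint_{\mathcal C\times\mathcal C}\varphi_{\Delta^2}(u-v)\,du\,dv .$$

*Proof.* Given $(\Lambda,Q)$ and $G$, the point $u=Gx+t-h(x)$ is uniform in $\mathcal C$. So given $(\Lambda,Q)$, it is independent of $G(x'-x)\sim N(0,\Delta^2I_k)$. A collision occurs exactly when $u+G(x'-x)\in\mathcal C$. ∎

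### 4.2 Near Pairs

**Lemma 4.4.** If the scheme has defect $K$, then
$$p(\Delta)\ge\exp\left(-3K-\frac{k\Delta^2}8-\frac{k\Delta^4}{32}\right).$$

*Proof.* Let $A=\mathcal C\cap B$ and $\tau=\Delta^2/2$. Since $\varphi_{2\tau}=\varphi_\tau*\varphi_\tau$,
$$\iint_{\mathcal C\times\mathcal C}\varphi_{2\tau}(u-v)\,du\,dv\ \ge\iint_{A\times A}\varphi_{2\tau}(u-v)\,du\,dv=\|1_A*\varphi_\tau\|_2^2 .$$
Let $\psi(w)=e^{-\|w\|^2/4}$. Then $\|\psi\|_2^2=(2\pi)^{k/2}$, and
$$(\varphi_\tau*\psi)(u)=(1+\tau/2)^{-k/2}e^{-\|u\|^2/(4+2\tau)}.$$
Every $u\in A$ has $\|u\|^2\le k$. By Cauchy–Schwarz,
$$\|1_A*\varphi_\tau\|_2^2\ \ge\ \frac{\langle 1_A,\varphi_\tau*\psi\rangle^2}{\|\psi\|_2^2}\ \ge\ \frac{|A|^2}{(2\pi)^{k/2}}\,(1+\tau/2)^{-k}e^{-k/(2+\tau)}.$$
We use $1+\tau/2\le e^{\tau/2}$ and $\frac1{2+\tau}\le\frac12-\frac\tau4+\frac{\tau^2}8$ to bound the right side from below by
$$\frac{|A|^2}{V_k}\,e^{-k\tau/4-k\tau^2/8}.$$
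Finally, $\mathbb E|A|^2\ge(\mathbb E|A|)^2\ge e^{-2K}V_k^2$ and $D\le e^KV_k$. The claim follows from Lemma 4.3. ∎

### 4.3 Far Pairs

**Lemma 4.5.** If the scheme has defect $K$, then
$$p(\Delta)\le\left(1+e^{-6K/k}\Delta^2/4\right)^{-k/2}.$$

*Proof.* Let $B'$ be a ball of volume $D$, and let $R$ be its radius. By Fact 2.3,
$$(R/\sqrt k)^k=D/|B|\le2\sqrt k\,e^K\le e^{3K},$$
so $R^2\le ke^{6K/k}$. The set $B'\cap(B'+w)$ is empty or lies in a ball of squared radius $R^2-\|w\|^2/4$. Its volume is therefore at most $D\exp(-k\|w\|^2/(8R^2))$. With $g$ a standard Gaussian vector, Lemma 2.4 gives
$$p(\Delta)\le\frac{\mathbb E\,|B'\cap(B'+\Delta g)|}{D}\le\mathbb E\exp\left(-\frac{k\Delta^2\|g\|^2}{8R^2}\right)=\left(1+\frac{k\Delta^2}{4R^2}\right)^{-k/2}.\qquad∎$$

### 4.4 Main Result

**Theorem 4.6 (Main Result, Exponent).** Suppose the scheme has defect $K\le k$, and let $\eta=\sqrt{K/k}$. Scale the input so that $r=\sqrt\eta$. Then for every $c>0$, the family of Definition 4.2 is $(r,cr,p_1,p_2)$-sensitive with
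$$\ln\frac1{p_1}=\frac{k\eta}8(1+25\eta),\qquad \ln\frac1{p_2}=\frac k2\ln\left(1+\frac{e^{-6\eta^2}c^2\eta}4\right).$$
Its exponent satisfies
$$\rho\le(1+25\eta)\left(\frac{e^{6\eta^2}}{c^2}+\frac\eta8\right).$$
For $c\ge1/2$, this is $1/c^2+O(\eta)$ with an absolute constant.

*Proof.* The bounds of Lemmas 4.4 and 4.5 decrease with $\Delta$, so it suffices to evaluate them at $\Delta=r$ and $\Delta=cr$. Since $K=k\eta^2$, we have $3K+k\eta/8+k\eta^2/32\le\frac{k\eta}8(1+25\eta)$. The bound on $\rho$ follows from $1/\ln(1+x)\le1/x+1/2$ for $x>0$. ∎

**Lemma 4.7 (Voronoi cells).** If a scheme with a fixed lattice $\Lambda$ has defect $K$, then so does rounding to the closest vector of $\Lambda$.

*Proof.* Send each point of $\mathcal C$ to the shortest vector of its coset. Up to null sets, this is a volume-preserving bijection onto the Voronoi cell. It does not increase norms, so it maps $\mathcal C\cap B$ into $B$. ∎

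## 5 Analysis of Two Tilings: Polar and Triangular Lattices

Sections 5.1 and 5.2 give a scheme with defect about $\sqrt k$ and nearly linear running time. Section 5.3 gives a scheme with defect $O(\log k)$. Throughout, $a\in(0,1/8)$ is a fixed constant, and $O(\cdot)$ may depend on $a$.

### 5.1 Polarization with Random Kernels

A *source* is a pair $S=(X,Y)$ of a bit $X$ and side information $Y$. With $P=\Pr[X=1\mid Y]$, define
$$H=\mathbb E\,h_2(P),\qquad Z=\mathbb E\,2\sqrt{P(1-P)},\qquad \chi=\mathbb E\,(1-2P)^2,\qquad \mu=\min(Z,\chi).$$
By Fact 2.6, $\min(H,1-H)\le\mu\le1$.

Take $\ell$ independent copies of $S$, collected as $(\mathbf X,\mathbf Y)$, and an independent uniform $M\in\mathrm{GL}_\ell(\mathbb F_2)$. Put $U=M\mathbf X$. The $i$-th *child* of $S$ is the bit $U_i$ with side information $(U_{<i},\mathbf Y,M)$. We mark its parameters with the subscript $i$.

**Lemma 5.1 (One step).** There is $\ell=\ell(a)$ such that every source satisfies $\sum_{i=1}^\ell\mu_i^a\le\ell^{1/2+3a}\mu^a$.

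*Proof.* Write $p(\cdot\mid\mathbf Y)$ for the conditional law of $\mathbf X$, and $\mathrm{wt}$ for Hamming weight.

*Case 1: $\mu=Z\le1/\ell$.* By subadditivity of the square root,
$$Z_i\le\mathbb E\sum_{x,x'}\sqrt{p(x\mid\mathbf Y)\,p(x'\mid\mathbf Y)},$$
where the sum is over ordered pairs for which the first nonzero coordinate of $M(x+x')$ is $i$. For a fixed $v=x+x'\neq 0$, this event has probability at most $2^{1-i}$. Also $\mathbb E\sum_x\sqrt{p(x\mid\mathbf Y)p(x+v\mid\mathbf Y)}=Z^{\mathrm{wt}(v)}$. Hence
$$Z_i\le2^{1-i}\big((1+Z)^\ell-1\big)\le4\ell\mu\,2^{-i}.$$

*Case 2: $\mu=\chi\le1/\ell$.* The conditional bias of the parity $\langle v,\mathbf X\rangle$ has mean square $\chi^{\mathrm{wt}(v)}$. Each nonzero parity of $U_{\le i}$ is a uniform nonzero parity of $\mathbf X$. By Parseval's identity,
$$\mathbb E\Big[2^i\sum_u\Pr[U_{\le i}=u\mid\mathbf Y,M]^2\Big]=1+\frac{2^i-1}{2^\ell-1}\big((1+\chi)^\ell-1\big)\le1+2\ell\mu\,2^{i-\ell}.$$
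Shannon entropy is at least collision entropy, so Jensen's inequality gives
$$1-H_i\le i-H(U_{\le i}\mid\mathbf Y,M)\le\log_2(1+2\ell\mu\,2^{i-\ell}).$$
By Fact 2.6, $\chi_i\le4\ell\mu\,2^{i-\ell}$.

In both cases $\sum_i\mu_i^a\le(4\ell\mu)^a/(1-2^{-a})$, which suffices for large $\ell$.

*Case 3: $\mu>1/\ell$.* The variable $\xi=-\log_2p(\mathbf X\mid\mathbf Y)$ has mean $\ell H$. It is a sum of $\ell$ independent nonnegative terms, and each term exceeds $s$ with probability at most $2^{1-s}$. Put $w=\ell^{1/2+a}$. Bernstein's inequality gives, uniformly over all sources,
$$\Pr[|\xi-\ell H|>w]\le\delta=2e^{-\Omega(\ell^{2a})}.$$

Suppose $i-1\ge\ell H+2w$. At most $2^{\ell H+w}$ vectors $x$ have $p(x\mid\mathbf Y)\ge2^{-\ell H-w}$, and $\mathbf X$ is among them except with probability $\delta$. Any other one is consistent with $U_{<i}$ with probability at most $2^{1-i}$. So $U_i$ can be predicted from its side information with error at most $\delta+2^{-w}$. By Jensen's inequality, $Z_i\le2\sqrt{\delta+2^{-w}}$.

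Suppose $i\le\ell H-2w$. By Lemma 2.7 and the triangle inequality, replacing $U_i$ by a fresh uniform bit moves the law of $(U_{\le i},\mathbf Y,M)$ by at most $2(\delta+2^{-w/2})$. This distance equals $\mathbb E|P_i-1/2|$, so $\chi_i\le4(\delta+2^{-w/2})$.

The indices of these two kinds contribute $o(1)$ to $\sum_i\mu_i^a$ as $\ell\to\infty$, and at most $4w+2$ indices remain. For large $\ell$, the sum is therefore at most $5w\le5\ell^{1/2+2a}\mu^a\le\ell^{1/2+3a}\mu^a$. ∎

Fix this $\ell$. For $k=\ell^n$, we define a random $k\times k$ integer matrix $F$ recursively, starting from $F=1$ for $n=0$. Split the input into $\ell$ blocks, and apply an independent copy of the transform of size $k/\ell$ to each. Then, for each $s\le k/\ell$, multiply the vector of the $s$-th outputs of the $\ell$ blocks by a fresh uniform $M_s\in\mathrm{GL}_\ell(\mathbb F_2)$, read as a $0/1$ integer matrix. Place the result in positions $(s-1)\ell+1,\dots,s\ell$.

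The determinant of $F$ is odd. Both $F$ and its inverse modulo $2$ can be applied in $O(k\log k)$ operations.

**Lemma 5.2 (Many steps).** Let $(\mathbf X,\mathbf Y)$ consist of $k$ independent copies of a source, and let $U=F\mathbf X\bmod2$. Then the entropies $H_i=H(U_i\mid U_{<i},\mathbf Y,F)$ satisfy
$$\sum_{i=1}^k\min(H_i,1-H_i)\le k^{1/2+3a}.$$
Moreover, given the probabilities $\Pr[X_s=1\mid Y_s]$, one can compute $\Pr[U_i=1\mid U_{<i},\mathbf Y,F]$ for $i=1,\dots,k$ in $O(k\log k)$ total time, as the values $U_i$ are supplied one by one.

*Proof.* Given the matrices, the first $(s-1)\ell$ outputs carry the same information as the first $s-1$ outputs of each block. The $s$-th outputs of the blocks, with their side information, are independent copies of one source. So positions $(s-1)\ell+1,\dots,s\ell$ hold the children of that source, up to side information that is independent of them. By Lemma 5.1 and induction, $\sum_i\mu_i^a\le k^{1/2+3a}$. The first claim follows because $\min(H_i,1-H_i)\le\mu_i\le\mu_i^a$.

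For the second claim, obtain recursively the conditional laws of the $s$-th outputs of the blocks. These outputs are conditionally independent. Summing over their $2^\ell$ joint values gives the next $\ell$ probabilities. Once those $\ell$ bits have been supplied, apply $M_s^{-1}$ modulo $2$ and pass one bit back to each block. The running time satisfies $T(k)=\ell T(k/\ell)+O(k)$. ∎

### 5.2 The Polar Lattice

Let $k\ge32$ be a power of $\ell$. Put
$$\sigma^2=\ln k,\qquad J=\lceil\log_2(4\ln k)\rceil,\qquad q=2^J .$$
Let $y\sim N(0,\sigma^2I_k)$. For $0\le j<J$, the $j$-th *bit plane* is $\mathbf X=\lfloor y/2^j\rfloor\bmod2$, with side information $\mathbf Y=y\bmod2^j$. All operations are coordinatewise. Let $H_{j,i}$ be the entropies of Lemma 5.2 for this plane.

**Lemma 5.3 (Bit planes).** We have $H_{j,i}\ge H_{j+1,i}$, and
$$\sum_{j,i}H_{j,i}\le\log_2(\sigma^kV_k)+2 .$$

*Proof.* Let $b\in\{0,1\}^k$ be uniform and independent of $(y,F)$, and let $O_j=(b+2^{-j}y)\bmod2$. Observing $O_j$ is equivalent to observing $\mathbf Y$ and $b\oplus\mathbf X$, and the latter is independent of $(y,F)$. Hence, with $Fb$ taken modulo $2$,
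$$H_{j,i}=H\big((Fb)_i\mid(Fb)_{<i},O_j,F\big).$$
Adding independent Gaussian noise modulo $2$ turns the pair $(b,O_{j+1})$ into a copy of $(b,O_j)$. The first claim follows by data processing.

By the chain rule,
$$\sum_{j,i}H_{j,i}=k\,H(\lfloor y_1\rfloor\bmod q\mid y_1\bmod 1)\le k\,H(\lfloor y_1\rfloor\mid y_1\bmod1).$$
The last entropy is the differential entropy of $y_1$, which is $\frac12\log_2(2\pi e\sigma^2)$, minus that of $y_1\bmod1$. By Poisson summation, the density of $y_1\bmod1$ is at most $1+2\sum_{m\ge1}e^{-2\pi^2\sigma^2m^2}\le1+1/k$. Its differential entropy is therefore at least $-2/k$. ∎

For integers $e_1,\dots,e_k\in\{0,\dots,J\}$, define
$$\Lambda_0=\{x\in\mathbb Z^k:\ (Fx)_i\equiv0\pmod{2^{e_i}}\ \text{ for all } i\}.$$
This lattice contains $q\mathbb Z^k$. Since $F$ is invertible modulo $q$, its determinant is $2^{\sum_ie_i}$.

---

**Algorithm 1.** Rounding $v\in\mathbb R^k$ to $\Lambda_0$. The seed $\omega\in[0,1]^{J\times k}$ is drawn uniformly once and is part of the rounding map.

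1. Let $f=v\bmod1$, let $s_i=(F\lfloor v\rfloor)_i\bmod2^{e_i}$ for all $i$, and let $w=0\in\mathbb Z^k$.
2. For $j=0,\dots,J-1$:
   - For $i=1,\dots,k$:
     - If $j<e_i$, set $U_i=2^{-j}(s_i-(Fw)_i)\bmod2$.
     - Otherwise set $U_i=1$ if $\omega_{j,i}\le\Pr[U_i=1\mid U_{<i},\mathbf Y=f+w,F]$ in plane $j$, and $U_i=0$ if not.
   - Set $w\leftarrow w+2^jb$, where $b\in\{0,1\}^k$ solves $Fb\equiv U\pmod 2$.
3. Let $\hat u\in[-q/2,q/2)^k$ be congruent to $f+w$ modulo $q$. Return $v-\hat u$.

---

**Theorem 5.4.** A randomized $\mathrm{poly}(k)$-time procedure outputs $F$ and $e_1,\dots,e_k$ such that the following holds with probability at least $9/10$. The lattice $\Lambda=\Lambda_0/\sigma$, with Algorithm 1 rescaled by $1/\sigma$ and a random seed, is a rounding scheme of defect $O(k^{1/2+4a})$. The scheme is stored and evaluated in $\tilde O(k)$ space and time.

*Proof.* **The algorithm is a rounding map.** At the start of round $j$, we have $(Fw)_i\equiv s_i$ modulo $2^{\min(j,e_i)}$. Indeed, if this holds and $j<e_i$, then the division by $2^j$ is exact, and the update extends the congruence to $2^{j+1}$. If $j\ge e_i$, the update does not affect the congruence. So $v-\hat u\in\Lambda_0$ at the end. Also, $\hat u$ depends on $v$ only through $f$ and $s$, which depend only on $v+\Lambda_0$.

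**Choice of the $e_i$.** Define the loss
$$\mathcal L=\sum_{i}\Big(\sum_{j<e_i}(1-H_{j,i})+\sum_{j\ge e_i}H_{j,i}\Big).$$
Since $H_{j,i}$ is nonincreasing in $j$, the minimum of $\mathcal L$ over $e$ equals $\sum_{j,i}\min(H_{j,i},1-H_{j,i})$. By Lemma 5.2, this is at most $Jk^{1/2+3a}$.

Each $H_{j,i}$ is the mean of $h_2$ of a conditional probability that we can compute from a sample of $(y,F)$. By Hoeffding's inequality, $O(k\log k)$ samples estimate all of them within $k^{-1/2}$, with probability at least $19/20$. Choose each $e_i$ to minimize its estimated loss. Then
$$\mathcal L\le Jk^{1/2+3a}+2J\sqrt k=O(k^{1/2+4a}).$$
Finally, draw a fresh $F$.

**The determinant.** We have $\sum_ie_i\le\sum_{j,i}H_{j,i}+\mathcal L$. By Lemma 5.3, $\det\Lambda\le2^{\mathcal L+2}V_k$.

**The overlap with the ball.** Run the algorithm on $v=y$. If the planes below $j$ have been recovered correctly, then the bits with $j<e_i$ receive their true values. Let $\pi(y)$ be the product, over the pairs with $j\ge e_i$, of the conditional probabilities of the true bits. For $y\in[-q/2,q/2)^k$, the algorithm returns $0$ with probability $\pi(y)$ over the seed. Moreover,
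$$\mathbb E_{F,y}[-\log_2\pi(y)]=\sum_i\sum_{j\ge e_i}H_{j,i}\le\mathcal L .$$
With probability at least $19/20$, the matrix $F$ satisfies $\mathbb E_y[-\log_2\pi(y)]\le20\mathcal L$. Fix such an $F$, and put $g=y/\sigma$. We use three events.

- By Markov's inequality, $\pi(y)\ge2^{-80\mathcal L}$ except with probability $1/4$.
- By the choice of $q$, we have $\|y\|_\infty<q/2$ except with probability $2/k\le1/16$.
- We have $k-4\sqrt k\le\|g\|^2\le k$ with probability at least $1/2-1/8$. This follows from Chebyshev's inequality and the fact that the median of $\|g\|^2$ is below $k$.

So all three hold on a set of vectors $g\in B$ of Gaussian measure at least $1/16$. On this set the Gaussian density is at most $e^{2\sqrt k}/V_k$. Therefore
$$\mathbb E_\omega|\mathcal C\cap B|\ge\tfrac1{16}\,2^{-80\mathcal L}e^{-2\sqrt k}\,V_k,$$
and the defect is $O(\mathcal L+\sqrt k)$.

**Running time.** In plane $j$, the probability of the bit value $b$ given $Y$ is proportional to
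$$\sum_{m\in\mathbb Z}\exp\big(-(Y+2^jb+2^{j+1}m)^2/(2\sigma^2)\big).$$
Polylogarithmically many terms give this sum to relative error $k^{-3}$. Every conditional probability used above is a ratio of sums of products of $k$ such values, so it changes by a factor $1\pm O(k^{-2})$. This changes $\pi$ by a factor $1\pm O(J/k)$ and each entropy estimate by $O(k^{-2})$, and neither affects the bounds. By Lemma 5.2, the $J$ rounds take $\tilde O(k)$ time. ∎

### 5.3 The Triangular Lattice

Let $k\ge16$. Let $L$ be lower triangular, with $L_{ii}=\sqrt{2\pi e}$ for $i<k$ and $L_{kk}=32k\sqrt{2\pi e}$. For $j<i$, let the entries $L_{ij}$ be independent and uniform in $[0,L_{ii})$. Put $\Lambda=L\mathbb Z^k$, $W=16\sqrt k$, and
$$S_t(u)=\sum_{i\le t}(u_i^2-1).$$

To choose a representative of a coset, we list the prefixes $u_{\le t}$ of its vectors for $t=1,\dots,k$, discarding every prefix with $S_t(u)>W$. The extensions of a prefix form an arithmetic progression, so each listed prefix costs $\mathrm{poly}(k)$ time. We return the shortest surviving vector, breaking ties lexicographically. If none survives, or if more than $28k^2e^{W/2}$ prefixes are listed, we return the representative in $\prod_i[0,L_{ii})$. This rule depends only on the coset, so it defines a rounding map.

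**Theorem 5.5.** This scheme has defect $\ln(32k^{3/2})$ and runs in time $e^{O(\sqrt k)}$.

*Proof.* The running time is clear, and $\det\Lambda=32kV_k$. Let
$$\Gamma=\{u\in B:\ -1\le S_t(u)\le W\text{ for all }t\}.$$

**The set $\Gamma$ is large.** The shell $k-1\le\|u\|^2\le k$ has volume at least $|B|/3$. A uniform point of the shell has the form $u=\|u\|\,g/\|g\|$ for a standard Gaussian vector $g$. Put
$$c_t=\sum_{i\le t}\Big(u_i^2-\frac{\|u\|^2}k\Big)=\frac{\|u\|^2}{\|g\|^2}\Big(S_t(g)-\frac tkS_k(g)\Big).$$
By Kolmogorov's inequality, $\max_t|S_t(g)|\le2\sqrt k$ with probability at least $1/2$. In that case $\|g\|^2\ge k/2$, and so $|c_t|\le8\sqrt k$ for all $t$.

Shift the coordinates of $u$ cyclically so that they start just after a minimizer of $c_t$. Since $c_k=0$, the new partial sums all lie in $[0,W]$. As $c_t-1\le S_t(u)\le c_t$ on the shell, the shifted point lies in $\Gamma$. There are $k$ cyclic shifts, so
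$$|\Gamma|\ge\frac{|B|}{6k}\ge\frac{V_k}{12k^{3/2}}.$$

**Each point of $\Gamma$ is likely to lie in the cell.** Fix $u\in\Gamma$ and $j\le t$. Consider the vectors $v=u+Lm$ for which the first nonzero entry of $m\in\mathbb Z^k$ is $m_j$. For $i>j$, the number $L_{ij}m_j$ is uniform modulo $L_{ii}$. Hence
$$\mathbb E\sum_{m_i}e^{-v_i^2/2}=\sqrt{2\pi}/L_{ii}$$
for any fixed $m_{<i}$. For coordinate $j$ we have $\sum_{m_j}e^{-v_j^2/2}\le1+\sqrt{2\pi}/L_{jj}\le2$.

If $S_t(v)\le W'$, then $\sum_{i=j}^tv_i^2\le W'+t-j+2$, because $S_{j-1}(v)=S_{j-1}(u)\ge-1$. The rows of $L$ are independent. So the expected number of prefixes $v_{\le t}$ of this kind with $S_t(v)\le W'$ is at most
$$e^{(W'+t-j+2)/2}\cdot2\prod_{i=j+1}^t\frac{\sqrt{2\pi}}{L_{ii}}\ \le\ 2e\cdot e^{W'/2}.$$
When $j<t=k$, the bound is smaller by a factor $32k$.

Take $W'=W$ and sum over $j$ and $t$. The expected number of listed prefixes, including those of $u$, is at most $7k^2e^{W/2}$. So the search is cut off with probability at most $1/4$.

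Now take $W'=0$ and $t=k$. The indices $j<k$ contribute at most $2e/32<1/4$ other vectors of $(u+\Lambda)\cap B$ in expectation. The index $j=k$ contributes none, since $L_{kk}>2\sqrt k$.

So with probability at least $1/2$, the search finishes and returns $u$. This gives $\mathbb E|\mathcal C\cap B|\ge|\Gamma|/2\ge V_k/(24k^{3/2})$. ∎

### 5.4 Main Result

**Theorem 5.6 (Main Result, Running Time).** Fix $\nu>0$. For all $d$, $r>0$ and $\epsilon\in(0,1/2)$, there are two hash families on $\mathbb R^d$ with the following properties. Each is $(r,cr,p_1,p_2)$-sensitive with $\rho\le1/c^2+\epsilon$ for all $c\ge1$ simultaneously.

1. The first is sampled, stored and evaluated in $O(d\epsilon^{-4-\nu})$ time and space, and has $\ln(1/p_1)=O(\epsilon^{-3-\nu})$. Its lattice is found by a one-time $\mathrm{poly}(1/\epsilon)$-time procedure that succeeds with probability at least $9/10$.
2. The second is evaluated in time $\tilde O(d\epsilon^{-2})+\exp(O(\epsilon^{-1}\sqrt{\log(1/\epsilon)}))$, and has $\ln(1/p_1)=O(\epsilon^{-1}\log(1/\epsilon))$.

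*Proof.* By Theorem 4.6, it suffices to make $\eta$ at most a small constant times $\epsilon$, and then $\ln(1/p_1)=O(k\epsilon)$. Computing $Gx$ takes $O(dk)$ time.

Theorem 5.4 gives $\eta=O(k^{-1/4+2a})$. Choose $a$ with $(1/4-2a)^{-1}<4+\nu$, and let $k$ be the least sufficient power of $\ell$. The shift can be drawn uniformly from $[0,q/\sigma)^k$, since $q\mathbb Z^k\subseteq\Lambda_0$. This proves the first part.

Theorem 5.5 gives $\eta=O(\sqrt{\log k/k})$, so $k=O(\epsilon^{-2}\log(1/\epsilon))$ suffices. Here the shift is uniform in $\prod_i[0,L_{ii})$. This proves the second part. ∎

The family studied in [CDGG18] is Definition 4.2 with one fixed lattice and closest-vector rounding.

**Corollary 5.7 (One lattice for all $c$).** For every $k\ge16$, there is a lattice in $\mathbb R^k$ whose closest-vector family has $\rho\le1/c^2+O(\sqrt{\log k/k})$ for all $c\ge1$. For large powers $k$ of $\ell$, a lattice with $\rho\le1/c^2+O(k^{-1/4+2a})$ for all $c\ge1$ can be constructed in randomized polynomial time.

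*Proof.* In Theorem 5.5, fix a lattice for which $|\mathcal C\cap B|$ is at least its mean. Apply Lemma 4.7 and Theorem 4.6 to this lattice and to the lattice of Theorem 5.4. ∎

### 5.5 Discussion

Table 1 compares the families for fixed $c$. The times exclude the initial random projection.

| Reference | Evaluation time | $\ln(1/p_1)$ |
|---|---|---|
| [AI06a] | $\exp(\tilde O(\epsilon^{-2}))$ | $\tilde O(\epsilon^{-1})$ |
| [CDGG18] | $\exp(O(\epsilon^{-2}))$ | $O(\epsilon^{-1})$ |
| Theorem 5.6, part 1 | $O(\epsilon^{-4-\nu})$ | $O(\epsilon^{-3-\nu})$ |
| Theorem 5.6, part 2 | $\exp(\tilde O(\epsilon^{-1}))$ | $\tilde O(\epsilon^{-1})$ |

*Table 1: Euclidean families with exponent $1/c^2+\epsilon$.*

The first family pays for its speed with smaller collision probabilities, and its constants grow quickly as $\nu\to0$. We do not know whether polynomial time is compatible with $\ln(1/p_1)=\tilde O(1/\epsilon)$. Also, Algorithm 1 does not find closest vectors. Theorem 4.6 shows that hashing does not need them, but we leave open whether a lattice with the optimal exponent can have an exact polynomial-time closest-vector algorithm.

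## 6 Applications

Section 6.1 treats the sphere, Section 6.2 treats $\ell_p$, and Section 6.3 gives the data structure.

### 6.1 Hashing on the Sphere

Call two unit vectors near if their inner product is at least $\alpha$, and far if it is at most $\beta$, where $0\le\beta<\alpha<1$. Put $\kappa(\alpha)=(1-\alpha)/(1+\alpha)$. Spherical LSH has limiting exponent $\kappa(\alpha)/\kappa(\beta)$ [AR15, AIR18]. For $\beta=0$ this equals $1/(2c^2-1)$ and is optimal [AIL+15].

**Theorem 6.1 (Sphere, informal version of Theorem A.1).** For fixed $\beta$ and $\nu>0$, there is a family on the unit sphere with $\rho\le\kappa(\alpha)/\kappa(\beta)+\epsilon$ and evaluation time $O(d\epsilon^{-4-\nu})$.

For $\beta=0$ this time is $d\cdot\mathrm{polylog}(1/p_2)$, whereas cross-polytope LSH needs time about $1/p_2$. The family rounds a short multiple of $Gx$, and keeps the result only if it is well correlated with $Gx$.

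### 6.2 Hashing in $\ell_p$

For $0<p\le2$, the optimal exponent in $\ell_p$ is $1/c^p$ [OWZ14]. Nguyen [Ngu13] attained it for $1<p<2$ by ball carving.

**Theorem 6.2 ($\ell_p$, informal version of Theorem B.1).** For $0<p\le2$, there is a family on $\ell_p^d$ with $\rho\le1/c^p+\epsilon$ and evaluation time $d\cdot\mathrm{poly}(1/\epsilon)$.

### 6.3 Near Neighbor Search

The query times of [AI06a, CDGG18] exceed $dn^{1/c^2}$ by a factor $\exp(\tilde O(\log^{2/3}n))$. The triangular lattice makes this factor polylogarithmic.

**Theorem 6.3 (Near neighbor search, informal version of Theorem C.1).** For fixed $c>1$, data-independent hashing solves Euclidean $c$-approximate near neighbor search with query time $d\,n^{1/c^2}\log^{O(1)}n$.

This result concerns data-independent hashing. The data-dependent structure of [AR15] has a smaller exponent.

## Appendix

**Roadmap.** Sections A, B and C prove the results of Sections 6.1, 6.2 and 6.3, respectively.

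## A Hashing on the Sphere

Take a rounding scheme of defect $K\le k$, and put
$$\eta=\sqrt{K/k},\qquad R^2=(1+\eta)k+3,\qquad\theta=\sqrt\eta\,k/R,\qquad T=\theta^2/2 .$$
Since $T=\frac{\eta k}{2}(1+\eta+3/k)^{-1}$, we have
$$\eta k/7\le T\le\eta k/2\le T+K/2+3/2. \tag{1}$$

Draw $(\Lambda,Q)$, $t$ and $G$ as in Definition 4.2. For a unit vector $x$, let $z=Gx$ and $y=Q(\sqrt\eta\,z+t)-t$. We *accept* if $\|y\|\le R$ and $\langle z,y\rangle\ge\sqrt\eta\,k$, and then the hash value is $y$. Otherwise the hash value, taken from a separate set of labels, is the sign pattern of $x$ with respect to $\lceil2T\rceil$ independent random hyperplanes [Cha02].

**Theorem A.1 (Formal version of Theorem 6.1).** Two unit vectors with inner product $\alpha\in[0,1]$ collide with probability between $e^{-T\kappa(\alpha)-O(K)}$ and $2e^{-T\kappa(\alpha)}$. For $\alpha\le0$, they collide with probability at most $2e^{-T}$. Consequently, for fixed $\beta\in[0,1)$ and small $\eta$,
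$$\rho\le\kappa(\alpha)/\kappa(\beta)+O(\eta).$$
With the scheme of Theorem 5.4, an excess of $\epsilon$ is reached in evaluation time $O(d\epsilon^{-4-\nu})$.

*Proof.* Fix $(\Lambda,Q,t)$. For $y\in\Lambda-t$ with $\|y\|\le R$, let $E_y$ be the set of $z$ that are accepted with value $y$. These sets are disjoint. Each nonempty one lies in a halfspace $\langle z,e\rangle\ge\theta$ with $e=y/\|y\|$, so $\gamma(E_y)\le e^{-T}$. The vectors $z=Gx$ and $z'=Gx'$ are standard Gaussian with correlation $\alpha$.

**Upper bound.** For $\alpha\ge0$ we use Lemma 2.5, as in [BM11]:
$$\sum_y\Pr[z,z'\in E_y]\le\sum_y\gamma(E_y)^{1+\kappa(\alpha)}\le e^{-T\kappa(\alpha)}.$$
One random hyperplane fails to separate the pair with probability $1-\arccos(\alpha)/\pi\le e^{-(1-\alpha)/2}$. So the sign patterns agree with probability at most $e^{-T(1-\alpha)}\le e^{-T\kappa(\alpha)}$.

For $\alpha\le0$, condition on $z\in E_y$. Then $\langle z',e\rangle$ is Gaussian with mean at most $0$ and variance at most $1$, so it reaches $\theta$ with probability at most $e^{-T}$. The sign patterns agree with probability at most $2^{-2T}\le e^{-T}$.

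**Lower bound for one set.** Write $z=\sqrt\alpha\,w+\sqrt{1-\alpha}\,g$ and $z'=\sqrt\alpha\,w+\sqrt{1-\alpha}\,g'$, with $w,g,g'$ independent standard Gaussian vectors. Let $f(w)=\Pr[z\in E_y\mid w]$, so that $\Pr[z,z'\in E_y]=\mathbb Ef^2$.

Let $\psi(w)=e^{b\langle w,e\rangle}$ with $b=\sqrt\alpha\,\theta/(1+\alpha)$. Given $z$, the vector $w$ has law $N(\sqrt\alpha\,z,(1-\alpha)I_k)$. Hence
$$\mathbb E[f\psi]\ge\gamma(E_y)\,e^{b\sqrt\alpha\,\theta+b^2(1-\alpha)/2},\qquad \mathbb E\psi^2=e^{2b^2}.$$
By Cauchy–Schwarz,
$$\Pr[z,z'\in E_y]\ge\gamma(E_y)^2\,e^{2T\alpha/(1+\alpha)}. \tag{2}$$

**The acceptance probability.** Given $(\Lambda,Q)$, the point $u=\sqrt\eta\,z-y$ is uniform in $\mathcal C$ and independent of $z$. It lies in $B$ with overall probability at least $e^{-K}V_k/D$.

For any fixed $u\in B$, the event
$$k\le\|z\|^2\le k+1,\qquad -1\le\langle z,u\rangle\le0$$
has probability $\Omega(1/k)$. Indeed, it suffices that the component of $z$ along $u$ lies in $[-k^{-1/2},0]$ and that the squared norm of the rest lies in $[k,k+1/2]$. These two events are independent, and each has probability $\Omega(k^{-1/2})$.

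On this event, $\langle z,y\rangle=\sqrt\eta\|z\|^2-\langle z,u\rangle\ge\sqrt\eta\,k$ and $\|y\|^2\le\eta(k+1)+2+k\le R^2$. So we accept, and
$$\mathbb E\sum_y\gamma(E_y)\ge\Omega(1/k)\,e^{-K}V_k/D .$$

**Summing over the sets.** Let $N$ be the number of points of $\Lambda-t$ with norm at most $R$. By (1),
$$\mathbb EN=(R^2/k)^{k/2}|B|/D\le e^{T+K/2+3}\,V_k/D .$$
We apply Cauchy–Schwarz once more, and use $D\le e^KV_k$ and $\pi k\le e^{2K}$:
$$\mathbb E\sum_y\gamma(E_y)^2\ \ge\ \frac{\big(\mathbb E\sum_y\gamma(E_y)\big)^2}{\mathbb EN}\ \ge\ e^{-T-O(K)}.$$
Together with (2), this gives the lower bound, because $1-2\alpha/(1+\alpha)=\kappa(\alpha)$.

**The exponent.** The bounds are monotone in the inner product, so
$$\rho\le\frac{T\kappa(\alpha)+O(K)}{T\kappa(\beta)-\ln2}.$$
By (1), $K/T\le7\eta$, which gives the stated bound on $\rho$. The running time follows as in Theorem 5.6. ∎

## B Hashing in $\ell_p$

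We compose our family with random Fourier features [RR07], as was done for filters in [Chr17].

**Theorem B.1 (Formal version of Theorem 6.2).** Let $0<p\le2$, and let $\epsilon>0$ be sufficiently small. There is a family on $\ell_p^d$ with evaluation time $d\cdot\mathrm{poly}(1/\epsilon)$ and $\rho\le1/c^p+O(\epsilon)$ for all $c\ge1$.

*Proof.* Scale the input so that $r^p=\epsilon$. Let $w_1,\dots,w_m$ have independent symmetric $p$-stable entries, normalized so that $\mathbb E\cos\langle w_i,x\rangle=e^{-\|x\|_p^p}$. Put
$$\Phi(x)=(2m)^{-1/2}\big(\cos\langle w_i,x\rangle,\ \sin\langle w_i,x\rangle\big)_{i\le m}.$$
Then $\|\Phi(x)-\Phi(x')\|^2$ is an average of $m$ independent variables in $[0,2]$ with mean $1-e^{-\|x-x'\|_p^p}$. This mean is at most $\epsilon$ for a near pair. For a far pair it is at least $\zeta=c^p\epsilon/(1+c^p\epsilon)\ge\epsilon/2$.

By Chernoff's bound, the squared distance is at most $(1+\epsilon)\epsilon$ for a near pair and at least $(1-\epsilon)\zeta$ for a far pair, except with probability $e^{-\Omega(m\epsilon^3)}$. Let $\tilde c^{\,2}$ be the second threshold divided by the first. Then $1/4\le\tilde c^{\,2}\le1/\epsilon$ and $1/\tilde c^{\,2}=1/c^p+O(\epsilon)$.

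Apply the first family of Theorem 5.6 to $\Phi(x)$ with these thresholds. By Theorem 4.6, its value of $\ln(1/p_2)$ lies between $\Omega(k\eta)=\Omega(K/\eta)=\Omega(1/\epsilon)$ and $\mathrm{poly}(1/\epsilon)$. So some $m=\mathrm{poly}(1/\epsilon)$, independent of $c$, makes the Chernoff error at most $\min(1/2,p_2)$. The composed family is then $(r,cr,p_1/2,2p_2)$-sensitive, and its exponent is $1/\tilde c^{\,2}+O(\epsilon)$. ∎

## C Near Neighbor Search

**Theorem C.1 (Formal version of Theorem 6.3).** Fix $c>1$. For $n$ points in $\mathbb R^d$ and a radius $r$, there is a data structure based on data-independent hashing with space $O(nd)+n^{1+1/c^2}\log^{O(1)}n$ and expected query time $O(d\,n^{1/c^2}\log^{O(1)}n)$. If some data point is within distance $r$ of the query, then with probability at least $9/10$ it returns a data point within distance $cr$.

*Proof.* Use the scheme of Theorem 5.5 with $k=\lceil\ln^2n/\ln\ln n\rceil$. Then $K=O(\ln\ln n)$, and one hash takes $O(dk)+e^{O(\sqrt k)}=O(dk)+n^{o(1)}$ time. Scale the input so that $r^2=4\ln n/(c^2k)$. Lemma 4.4 gives
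$$\ln\frac1{p_1}\le3K+\frac{\ln n}{2c^2}+\frac{\ln^2n}{2c^4k}=\frac{\ln n}{2c^2}+O(\ln\ln n).$$
Lemma 4.5 and $\ln(1+x)\ge x-x^2/2$ give
$$\ln\frac1{p_2}\ge\frac{\ln n}2\Big(1-\frac{6K}k\Big)-\frac{\ln^2n}{4k}=\frac{\ln n}2-O(\ln\ln n).$$

To keep the number of hash evaluations small, we reuse functions in pairs, as in [AI06b]. Draw two groups of $m=\lceil3/p_1\rceil$ independent functions. For each of the $m^2=n^{1/c^2}\log^{O(1)}n$ pairs with one function from each group, build a table keyed by the two hash values. A query scans its $m^2$ buckets and stops at the first point within distance $cr$.

A point within distance $r$ collides with the query under some function of each group, except with probability $2e^{-3}<1/10$. The expected number of scanned points at distance more than $cr$ is at most $m^2np_2^2=n^{1/c^2}\log^{O(1)}n$. The $2m$ hash evaluations cost $d\,n^{1/(2c^2)+o(1)}$, which is of lower order. The tables take $nm^2\log^{O(1)}n$ space, and the points and hash functions take $O(nd)$. ∎
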